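\documentclass[11pt,leqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{label=\textit{(\roman*)}}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Bez}{{\mathcal D}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ttop}{\mathrm{top}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
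\newtheorem{remark}[theorem]{Remark}
\newtheorem{art}[theorem]{}

\begin{document}

\title[Entropy of symbolic algebraic varieties]{Sparse polynomial maps and the entropy of symbolic algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov and Yomdin computed the entropy of a holomorphic self-map from its degrees, and Smillie did the same for complex H\'enon maps. Lind, Schmidt and Ward computed the entropy of $\Z^k$-actions defined by binomial equations. We prove an entropy formula for nonlinear polynomial equations over $\Z^k$ and over sofic groups. For every proper evolution system, the entropy of the bounded solutions is the logarithm of the B\'ezout number, and there is a measure of maximal entropy. For monic systems over any sofic group, the formula holds outside a pluripolar set of constant terms.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
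\tableofcontents

%----------------------------------------------------------------------
\section{Introduction}

Topological entropy is the growth rate of the number of orbits which can be told apart at a finite resolution. A dynamical system given by polynomial equations has a second growth rate, obtained by counting solutions with B\'ezout's theorem. For the iteration of a single map, the comparison of the two is classical. This paper is about the same comparison for equations indexed by the elements of a group, such as partial difference equations on the lattice $\Z^k$.

\subsection{Entropy of a single map} \label{subsec: single map}
A holomorphic self-map of $\mathbb P^m$ given by forms of degree $d$ has entropy $\log(d^m)$. The upper bound is due to Gromov \cite{Gro03}, who compared separated orbits with the volume of the iterated graph. The lower bound is due to Misiurewicz and Przytycki \cite{MP77}. Yomdin's theorem on volume growth \cite{Yom87} gives the sharp lower bound on every compact K\"ahler manifold. Newhouse \cite{New89} used it to show that entropy is upper semicontinuous on the invariant measures of a $C^\infty$-map, so that a measure of maximal entropy exists.

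Let $p$ be a complex polynomial of degree $d\geq 2$ and let $a\neq 0$. The orbits of a H\'enon map are the solutions of
\begin{equation} \label{henon}
p(x_v)=x_{v+1}+ax_{v-1} \qquad (v\in\Z).
\end{equation}
Friedland and Milnor \cite{FM89} showed that the shift on the bounded solutions has entropy at most $\log d$, and they conjectured equality for all $p$ and $a$. Smillie \cite{Smi90} proved this by means of Yomdin's theorem.

\subsection{Algebraic actions} \label{subsec: algebraic actions}
Let $\Gamma$ be a countable group and let $f=\sum_s f_s s\in\Z[\Gamma]$. The binomial equations $\prod_s x_{gs}^{f_s}=1$, $g\in\Gamma$, define a shift invariant subgroup of $(S^1)^\Gamma$. For $\Gamma=\Z^k$ and $f\neq 0$, Lind, Schmidt and Ward \cite{LSW90} proved that its entropy is the logarithmic Mahler measure of $f$. Deninger \cite{Den06} found that the Fuglede--Kadison determinant takes the place of the Mahler measure for non-commutative groups. The general formula was proved by Li and Thom \cite{LT14} for amenable groups and by Hayes \cite{Hay16} for sofic groups. In the latter case, entropy is understood in the sense of Bowen \cite{Bow10} and of Kerr and Li \cite{KL11}. All these results depend on the group structure of the space of solutions.

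\subsection{Symbolic algebraic varieties} \label{subsec: symbolic}
Let $S$ be a finite subset of $\Gamma$ and let $P\colon(\C^m)^S\to\C^m$ be a polynomial map. We consider the infinite system
\begin{equation} \label{the system}
P\big((x_{gs})_{s\in S}\big)=0\qquad(g\in\Gamma)
\end{equation}
in unknowns $x_g\in\C^m$. Its solution set is a \emph{symbolic algebraic variety} in the sense of Gromov \cite{Gro99a}, who proposed in \cite{Gro99b} to carry numerical invariants of finite dimensional spaces over to such shift spaces. We write $X_P$ for the set of bounded solutions. If the components of $P$ have degrees $d_1,\dots,d_m$, then B\'ezout's theorem suggests that $X_P$ has $d_1\cdots d_m$ points per element of $\Gamma$. This leads to the problem of deciding whether
\begin{equation} \label{bezout formula}
h(X_P)=\log(d_1\cdots d_m).
\end{equation}
For \eqref{henon}, this is the conjecture of Friedland and Milnor.

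If the sites are weakly coupled, then the implicit function theorem identifies $X_P$ with a full shift. This is the anti-integrable limit of Aubry and Abramovici \cite{AA90}, which MacKay and Sepulchre \cite{MS95} studied on general networks. Bertelson and Gromov \cite{BG04} gave homological lower bounds for the number of critical points of lattice energies in finite volume. Such counts do not bound the entropy, as the points might be close to each other. To our knowledge, \eqref{bezout formula} has been open beyond weak coupling already for the analogue of \eqref{henon} on $\Z^2$.

\subsection{A running example} \label{subsec: running example}
Let $\Gamma$ be given with a finite symmetric generating set $S_0$ not containing $1$. For $a\in\C$, the stationary Allen--Cahn equation on the Cayley graph is
\begin{equation} \label{allen-cahn}
x_g^3-x_g=a\sum_{s\in S_0}(x_{gs}-x_g)\qquad(g\in\Gamma).
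\end{equation}
For $a=0$, and hence for small $a$, the bounded solutions form a full shift on three symbols. Now let $\Gamma=\Z^2$ with the standard generators. For real $a\geq 1/8$, the linearization at $x=0$ is not invertible, and the perturbation argument is no longer available. We will see in Example \ref{running example: evolution} that the entropy is nevertheless $\log 3$ for every $a\in\C$, and that the same holds on free groups. Arbitrary sofic groups are considered in Example \ref{running example: arithmetic}.

\subsection{Goals} \label{subsec: goals}
Our aim is to prove \eqref{bezout formula} with no smallness condition on the coupling. As in finite dimension, solutions may be lost at infinity or absorbed by multiplicities, so some hypotheses are needed. The first phenomenon is excluded by a properness condition. The second is excluded if one can solve linearly for the latest variable with respect to a time function on $\Gamma$, as in \eqref{henon}. For such systems, we also extend Newhouse's theorem. Without a time function, we obtain \eqref{bezout formula} for generic constant terms and under an arithmetic hypothesis. We do not determine the entropy of an arbitrary system \eqref{the system}. It can be smaller than the B\'ezout bound, see Example \ref{example: strict}.

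\subsection{Sparse polynomial maps} \label{subsec: intro sparse}
Replacing $\Gamma$ by a finite model turns \eqref{the system} into a polynomial map $F\colon\C^N\to\C^N$. This map is \emph{sparse}: its degrees and coefficients are bounded, each equation involves boundedly many variables, and each variable occurs in boundedly many equations. B\'ezout's theorem counts the zeros of $F$. To get entropy from this count, we need to know that the zeros do not form large clusters.

Our main tool is a bound for such clusters which is uniform in $N$. Consider the zeros in a fixed polydisc at which the Jacobian determinant has modulus at least $e^{-AN}$. We show in Corollary \ref{cluster bound} that at most
$$\exp\Big(CN\big/\sqrt{\log(1/\varepsilon)}\Big)$$
of them lie in a set of small diameter $\varepsilon$ for the normalized $\ell^2$-norm. As in Yomdin's work, the proof uses local approximation by algebraic sets of small degree. His reparametrization lemma has constants depending on the dimension, and we do not use it. We apply instead a Lyapunov--Schmidt reduction at each scale. It leaves only a small proportion of the variables, and B\'ezout's theorem is applied to these alone.

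\subsection{Notation and terminology} \label{subsec: notation}
For $x\in\C^N$, we put $|x|_\infty\coloneqq\max_v|x_v|$ and $\|x\|\coloneqq(\frac1N\sum_v|x_v|^2)^{1/2}$. Distances refer to $\|\ \|$, and $\langle\ ,\ \rangle$ is the associated scalar product, linear in the first argument. For a matrix, $\|\ \|$ is the operator norm. For $Z\subset\C^N$, let $\cov(Z,\varepsilon)$ be the least number of sets of diameter at most $\varepsilon$ which cover $Z$. We call $Z$ \emph{$\varepsilon$-separated} if distinct points of $Z$ have distance greater than $\varepsilon$.

\subsection*{Groups}
We fix a countably infinite sofic group $\Gamma$ and a sofic approximation $\Sigma=(V_n)_{n\in\N}$, see \ref{sofic approximations}. Amenable groups and residually finite groups are sofic. The group acts on $(\C^m)^\Gamma$, endowed with the product topology, by $(\gamma x)_g=x_{\gamma^{-1}g}$. We denote topological and measure entropy by $h_\Sigma$. For amenable $\Gamma$, these are the classical entropies and do not depend on $\Sigma$ \cite{KL13}.

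\subsection*{Systems}
We fix a finite set $S\subset\Gamma$ with $1\in S$. A \emph{system} is a polynomial map $P=(P_1,\dots,P_m)$ in variables $x_s=(x_{s,1},\dots,x_{s,m})$, $s\in S$, with $d_k\coloneqq\deg P_k\geq1$. We put $\Bez\coloneqq d_1\cdots d_m$. Let $P^\ttop$ be the system formed by the homogeneous parts of degrees $d_1,\dots,d_m$. The compact set of solutions of \eqref{the system} with $|x|_\infty\leq R$ is denoted by $X_P(R)$.
\begin{itemize}
\item $P$ is \emph{monic} if $P_k^\ttop=x_{1,k}^{d_k}$ for all $k$.
\item $P$ has \emph{no zeros at infinity} if $X_{P^\ttop}=\{0\}$.
\item $(P,\Sigma)$ is \emph{proper} if $P$ is monic, or if $P$ has no zeros at infinity and $\Sigma$ consists of finite quotients of $\Gamma$.
\item $P$ is an \emph{evolution system} if there are a homomorphism $\theta\colon\Gamma\to\R$, an element $s_0\in S$ and $L\in\mathrm{GL}_m(\C)$ such that $\theta(s)<\theta(s_0)$ for all $s\in S\setminus\{s_0\}$ and such that $P-Lx_{s_0}$ does not involve $x_{s_0}$.
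\end{itemize}

\subsection{Main results} \label{subsec: main results}
We begin with the B\'ezout formula.

\begin{theointro} \label{theorem A}
If $(P,\Sigma)$ is proper, then $X_P$ is compact and $h_\Sigma(X_P)\leq\log\Bez$. If in addition $P$ is an evolution system, then
$$h_\Sigma(X_P)=\log\Bez.$$
\end{theointro}

In particular, let $p$ be a polynomial of degree $d\geq2$ and let $(a_s)_{s\in\Z^k\setminus\{0\}}$ be a non-zero finitely supported family of complex numbers. Then the bounded solutions of
\begin{equation} \label{lattice henon}
p(x_v)=\sum_s a_sx_{v+s}\qquad(v\in\Z^k)
\end{equation}
have entropy $\log d$. For $k=1$, this contains Smillie's theorem for \eqref{henon}. The inequality in Theorem \ref{theorem A} is Theorem \ref{upper bound}, and the equality is Theorem \ref{entropy formula}. For the latter, we perturb the finite models so that all their zeros have large Jacobian, and then we apply the cluster bound at two scales.

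The next result does not need properness.

\begin{theointro} \label{theorem B}
Let $P$ be an evolution system and let $R>0$. Then $\mu\mapsto h_\Sigma(\mu)$ is upper semicontinuous on the invariant probability measures of $X_P(R)$. If $(P,\Sigma)$ is proper, then $X_P$ carries an invariant probability measure of entropy $\log\Bez$.
\end{theointro}

This is shown in Theorem \ref{semicontinuity} and Corollary \ref{ma measure}. It applies also to real solutions, for instance to coupled logistic maps with any coupling strength (Example \ref{example: coupled map lattices}).

Our last result holds for every sofic group. We write $F_n$ for the finite model of $P$ on $V_n$, see \ref{finite models}. If $V_n$ is a quotient of $\Gamma$, then the zeros of $F_n$ are periodic solutions of \eqref{the system}.

\begin{theointro} \label{theorem C}
Let $P$ be a monic system.
\begin{enumerate}
\item For all $c\in\C^m$ outside a pluripolar set, we have $h_\Sigma(X_{P-c})=\log\Bez$.
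\item If the coefficients of $P$ are algebraic numbers and if $Z_n$ is the set of simple zeros of $F_n$, then
$$h_\Sigma(X_P)\geq\limsup_{n\to\infty}\frac{\log|Z_n|}{|V_n|}.$$
In particular, $h_\Sigma(X_P)=\log\Bez$ if infinitely many $F_n$ have only simple zeros.
\end{enumerate}
\end{theointro}

The proof is given in Section \ref{section: monic}. The lower bound for the Jacobians comes from plurisubharmonicity in the first part and from the product formula in the second.

%----------------------------------------------------------------------
\section{Finite models and entropy} \label{section: finite models}

This section expresses the entropy of $X_P(R)$ in terms of polynomial maps in finitely many variables.

\begin{art} \label{sofic approximations}
A \emph{sofic approximation} $\Sigma$ is a sequence of non-empty finite sets $V_n$ with permutations $v\mapsto vg$ of $V_n$ for $g\in\Gamma$, subject to the following conditions. We have $v1=v$ for all $v$. For fixed $g,g'\in\Gamma$, we have $(vg)g'=v(gg')$ for all but $o(|V_n|)$ points $v$. For fixed $g\neq1$, we have $vg\neq v$ for all but $o(|V_n|)$ points $v$.

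We say that $\Sigma$ \emph{consists of finite quotients} if every $V_n$ is a quotient group of $\Gamma$ and the permutations are given by right multiplication.
\end{art}

\begin{definition} \label{definition: sparse}
Let $\Lambda\geq2$ be an integer. A polynomial map $F\colon\C^N\to\C^N$ is \emph{$\Lambda$-sparse} if the following two conditions hold.
\begin{enumerate}
\item Every component has degree at most $\Lambda$, involves at most $\Lambda$ variables and has coefficients of modulus at most $\Lambda$.
\item Every variable occurs in at most $\Lambda$ components.
\end{enumerate}
\end{definition}

\begin{art} \label{finite models}
Let $N_n\coloneqq m|V_n|$. The \emph{finite model} of $P$ on $V_n$ is the polynomial self-map $F_n$ of $(\C^m)^{V_n}=\C^{N_n}$ defined by
$$F_n(x)_v\coloneqq P\big((x_{vs})_{s\in S}\big).$$
The same formula with $\Gamma$ in place of $V_n$ defines a self-map $F_\Gamma$ of $(\C^m)^\Gamma$. Since $v\mapsto vs$ is a permutation, there is $\Lambda$ such that $F_n-y$ is $\Lambda$-sparse for all $n$ and all $y\in\C^{N_n}$ with $|y|_\infty\leq1$.
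\end{art}

\begin{lemma} \label{properness}
Let $(P,\Sigma)$ be proper.
\begin{enumerate}
\item For every $B\geq0$, there is $R$ independent of $n$ such that $|F_n(x)|_\infty\leq B$ implies $|x|_\infty\leq R$. The same holds for $F_\Gamma$ and bounded $x$. In particular, $X_P=X_P(R)$ for large $R$.
\item The map $F_n$ is finite, and $\dim_\C\C[x]/(F_n-y)=\Bez^{|V_n|}$ for every $y\in\C^{N_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be $F_n$ or $F_\Gamma$, and let $F^\ttop$ be the corresponding map for $P^\ttop$. We claim that there is $c>0$, independent of $n$, such that $|F^\ttop(x)|_\infty>c$ whenever $|x|_\infty=1$. For monic $P$, we can take $c=1/2$. In the other case, it suffices to treat $F_\Gamma$, because configurations on a quotient lift to $\Gamma$. If the claim failed, then suitable translates would give a sequence $x^{(i)}$ with $|x^{(i)}|_\infty\leq1$, $|x^{(i)}_1|_\infty\geq1/2$ and $|F^\ttop_\Gamma(x^{(i)})|_\infty\to0$. Any limit point would be a non-zero element of $X_{P^\ttop}$. This proves the claim.

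Let $\rho\coloneqq|x|_\infty\geq1$. By homogeneity, some component of $F(x)$ has modulus at least $\rho^{d_k-1}(c\rho-C)$, where $C$ depends only on $P$. This yields (i). The leading forms of $F_n$ have no common zero in projective space, and so (ii) is B\'ezout's theorem.
\end{proof}

\begin{art} \label{topological entropy}
Fix $R>0$ and let $K\subset\C^m$ be the closed polydisc of radius $R$. For $\eta>0$, we put
$$M_n(\eta)\coloneqq\{x\in K^{V_n}\mid\|F_n(x)\|\leq\eta\}.$$
The topological entropy of $X\coloneqq X_P(R)$ is
\begin{equation} \label{entropy definition}
h_\Sigma(X)=\sup_{\varepsilon>0}\ \inf_{\eta>0}\ \limsup_{n\to\infty}\frac{\log\cov(M_n(\eta),\varepsilon)}{|V_n|}.
\end{equation}
This is the definition of Kerr and Li \cite[\S2]{KL13}, applied to the dynamically generating pseudometric $\|x_1-x_1'\|$ on $X$. They count almost equivariant maps $\varphi\colon V_n\to X$. If the equivariance is good enough, then $(\varphi(v)_1)_v$ lies in $M_n(\eta)$. Conversely, let $x\in M_n(\eta)$ with $\eta$ small and $n$ large. For most $v$, the configuration $x^v\coloneqq(x_{vg})_{g\in\Gamma}$ almost solves any prescribed finite part of \eqref{the system}. By compactness, it is close to a point $\varphi(v)$ of $X$, and the resulting map $\varphi$ is almost equivariant.
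\end{art}

\begin{art} \label{measure entropy}
Let $\mu$ be an invariant probability measure on $X$. For a weak-$*$ open neighborhood $\mathcal O$ of $\mu$ among the probability measures on $K^\Gamma$, let $M_n(\mathcal O)$ be the set of $x\in K^{V_n}$ with $|V_n|^{-1}\sum_v\delta_{x^v}\in\mathcal O$. Then $h_\Sigma(\mu)=\sup_{\varepsilon>0}h_\Sigma(\mu,\varepsilon)$, where
$$h_\Sigma(\mu,\varepsilon)\coloneqq\inf_{\mathcal O}\ \limsup_{n\to\infty}\frac{\log\cov(M_n(\mathcal O),\varepsilon)}{|V_n|},$$
see \cite[\S3]{KL13} and \cite[\S3]{Aus16}. By definition, $h_\Sigma(\mu,\varepsilon)$ is upper semicontinuous in $\mu$. Since $P$ vanishes $\mu$-almost everywhere, for every $\eta>0$ we have $M_n(\mathcal O)\subset M_n(\eta)$ as soon as $\mathcal O$ is small enough. The variational principle \cite{KL11} states that $h_\Sigma(X)=\sup_\mu h_\Sigma(\mu)$.
\end{art}

%----------------------------------------------------------------------
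\section{The upper bound} \label{section: upper bound}

Formula \eqref{entropy definition} counts approximate zeros of $F_n$, and these need not be close to true zeros. We count them with an auxiliary function and a Schwarz lemma, a method familiar from transcendence theory \cite{Bom70}. Throughout this section, $(P,\Sigma)$ is proper.

\begin{lemma} \label{auxiliary function}
Let $B,\varepsilon>0$ and $0<\gamma\leq1$. There is $\eta>0$ such that the following holds for all $n$, where $N\coloneqq N_n$ and $\ell\coloneqq\lceil\gamma N\rceil$. If $|y|_\infty\leq B$, then every $\varepsilon$-separated subset of $\{x\mid|F_n(x)-y|_\infty\leq\eta\}$ has at most $\Bez^{|V_n|}\binom{N+\ell-1}{N}$ elements.
\end{lemma}

\begin{proof}
Let $M\coloneqq1+\Bez^{|V_n|}\binom{N+\ell-1}{N}$. Then $M\leq e^{C_1N}$ with $C_1$ depending only on $P$. We choose $\lambda>0$ with $\lambda\varepsilon^2/2=C_1+1$. Suppose that there are $\varepsilon$-separated points $x_1,\dots,x_M$ with $|F_n(x_i)-y|_\infty\leq\eta<1$. The entire functions
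$$f_i(z)\coloneqq\exp\Big(\lambda N\big(\langle z,x_i\rangle-\tfrac12\|x_i\|^2\big)\Big)$$
satisfy
\begin{equation} \label{peak functions}
|f_i(z)|=e^{\lambda N\|z\|^2/2}\,e^{-\lambda N\|z-x_i\|^2/2}.
\end{equation}

Let $I$ be the ideal generated by the $N$ components of $F_n-y$. The module $\bigoplus_{k<\ell}I^k/I^{k+1}$ is generated over $\C[z]/I$ by the monomials of degree less than $\ell$ in these components. By Lemma \ref{properness}, we get $\dim\C[z]/I^\ell<M$. Taylor expansion at the finitely many zeros of $I$ gives a linear map from the entire functions to $\C[z]/I^\ell$. Hence there is $f=\sum_ic_if_i$ with $\max_i|c_i|=1$ such that
\begin{equation} \label{vanishing}
|f|=O\big(|F_n-y|_\infty^\ell\big)\quad\text{near every point of }F_n^{-1}(y).
\end{equation}
We may assume $|c_1|=1$. Then \eqref{peak functions} gives $|f(x_1)|\geq1-Me^{-\lambda N\varepsilon^2/2}\geq1/2$.

Since $F_n$ is a finite branched covering, the maximum of $\log|f|$ over its fibers is a plurisubharmonic function on $\C^N$. Therefore
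$$\phi(t)\coloneqq\max\big\{\log|f(z)|\ \big|\ F_n(z)=y+t(F_n(x_1)-y)\big\}$$
is subharmonic in $t\in\C$, and $\phi(1)\geq-\log2$. By \eqref{vanishing}, we have $\phi(t)\leq\ell\log|t|+O(1)$ for $t\to0$. Let $R'$ be the radius given by Lemma \ref{properness} for $B+1$. For $|t|\leq1/\eta$, we deduce from \eqref{peak functions} that $\phi(t)\leq C_2N$, where $C_2\coloneqq C_1+\lambda R'^2/2$. The maximum principle for $\phi(t)-\ell\log|t|$ now gives
$$-\log2\leq\phi(1)\leq C_2N+\ell\log\eta\leq(C_2+\gamma\log\eta)N.$$
This is impossible for $\eta\coloneqq e^{-(C_2+1)/\gamma}$.
\end{proof}

\begin{theorem} \label{upper bound}
If $(P,\Sigma)$ is proper, then $h_\Sigma(X_P)\leq\log\Bez$.
\end{theorem}

\begin{proof}
We choose $R$ with $X_P=X_P(R)$, and $B$ such that $|F_n|_\infty\leq B$ on $K^{V_n}$ for all $n$. Given $\varepsilon$ and $\gamma$, let $\eta$ be as in Lemma \ref{auxiliary function}. Let $\mathcal N$ be a finite $\eta$-dense subset of the closed disc of radius $B$.

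Let $0<\beta\leq1/2$ and $x\in M_n(\eta\sqrt\beta)$. At most $\beta N_n$ coordinates of $F_n(x)$ have modulus greater than $\eta$. Hence $|F_n(x)-y|_\infty\leq\eta$ for a vector $y$ with at most $\beta N_n$ non-zero coordinates, all of them in $\mathcal N$. The number of such $y$ is at most $e^{\delta(\beta)N_n}$, where $\delta(\beta)\to0$ for $\beta\to0$. Similarly, $\binom{N_n+\ell-1}{N_n}\leq e^{\delta'(\gamma)N_n}$, where $\delta'(\gamma)\to0$ for $\gamma\to0$. Applying the lemma to a maximal $\varepsilon$-separated subset of $M_n(\eta\sqrt\beta)$, we get
$$\cov\big(M_n(\eta\sqrt\beta),2\varepsilon\big)\leq\Bez^{|V_n|}\,e^{(\delta(\beta)+\delta'(\gamma))N_n}.$$
The claim follows from \eqref{entropy definition} by letting first $\beta\to0$ and then $\gamma\to0$.
\end{proof}

\begin{example} \label{example: strict}
The inequality can be strict. Consider the monic equation $x_v^3=x_{v-1}x_{v+1}$ over $\Z$. A solution with one zero entry vanishes identically. For any other bounded solution, we have $\log|x_v|=-\alpha\lambda^v-\beta\lambda^{-v}$ with $\lambda=(3+\sqrt5)/2$ and $\alpha,\beta\geq0$. By recurrence, every invariant probability measure is carried by $0$ and by the set where $\alpha=\beta=0$. This set is a $2$-torus, on which the shift is an automorphism with eigenvalues $\lambda^{\pm1}$. So the entropy is $\log\lambda<\log3$.
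\end{example}

%----------------------------------------------------------------------
\section{Clusters of zeros of sparse maps} \label{section: clusters}

No group is involved in this section. We fix a $\Lambda$-sparse map $F\colon\C^N\to\C^N$. The letters $C$ and $r_0$ denote positive constants which depend only on $\Lambda$ and which may change from line to line. It is essential that they do not depend on $N$.

\subsection{Regular points}

\begin{art} \label{elementary facts}
Suppose that a matrix has at most $\Lambda$ non-zero entries in every row and every column, all of modulus at most $c$. Then its norm is at most $\Lambda c$. In particular, $\|DF(x)\|\leq C$ for $|x|_\infty\leq\Lambda$.

For $t>0$, let $\cut_t\colon\C^N\to\C^N$ be the map which replaces each coordinate by the nearest point of the closed disc of radius $t$. It is $1$-Lipschitz, and $\|\cut_t(\xi)\|\leq t$. By Chebyshev's inequality, $\xi$ and $\cut_t(\xi)$ differ in at most $N\|\xi\|^2/t^2$ coordinates.

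For an $N\times N$-matrix $J$, let $\nu(J,t)$ be the number of singular values smaller than $t$, divided by $N$.
\end{art}

\begin{definition} \label{definition: regular}
Let $T>0$. A point $x\in\C^N$ is \emph{$T$-regular} if $|x|_\infty\leq\Lambda$, if $\|F(x)\|\leq e^{-T}$ and if
$$\nu\big(DF(x),e^{-r}\big)\leq\Lambda/r\qquad\text{for all }0<r\leq T.$$
\end{definition}

Note that a $T$-regular point is $T'$-regular for every $T'\leq T$.

\subsection{Passing from one scale to the next}

\begin{proposition} \label{one step}
Let $r\geq r_0$ and let $Z$ be a set of $r^2$-regular points of diameter at most $e^{-r}$. Then
$$\cov(Z,e^{-2r})\leq\exp(CN/\sqrt r).$$
\end{proposition}

\begin{proof}
We may assume that $Z$ is non-empty, and we fix $a\in Z$. Let $Z'$ be a maximal $\frac12e^{-2r}$-separated subset of $Z$. It is finite, and it suffices to bound $|Z'|$. We use the parameters
$$\alpha\coloneqq e^{-r/4},\quad t\coloneqq e^{-r/2},\quad\kappa\coloneqq e^{-r/5},\quad\tau\coloneqq e^{-r^{3/2}},\quad\eta\coloneqq\tau^7,\quad\ell\coloneqq\lceil40\sqrt r\,\rceil.$$
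Note that $\kappa^\ell\leq\tau^8$. All inequalities between these parameters below hold once $r_0$ is large enough. We will construct a few algebraic sets of small dimension and small degree which pass close to many points of $Z'$.

\vspace{2mm}\noindent
Step 1: {\it Let $j'\coloneqq\lfloor\Lambda Nr^{-3/2}\rfloor$. There are a subspace $H\subset\C^N$ with $\dim H\leq50j'$ and a subset $Z''\subset Z'$ with $|Z'|\leq2^{j'}|Z''|$ having the following property. For every $x\in Z''$, there is an $\R$-linear map $\C^N\to\C^N\times H$, $y\mapsto(\zeta,b)$, with}
\begin{equation} \label{linear solver}
DF(x)\zeta+b=y\qquad\text{and}\qquad\|\zeta\|\leq\tau^{-2}\|y\|.
\end{equation}

\vspace{2mm}\noindent
For $x\in Z'$, let $T_x$ be spanned by left singular vectors of $DF(x)$ belonging to its $j'$ smallest singular values. By regularity, the other singular values are at least $\tau$. Hence $DF(x)$ has a right inverse on $T_x^\perp$ of norm at most $\tau^{-1}$. If $j'=0$, then we take $H=0$ and $Z''=Z'$.

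Let $j'\geq1$, so that $Nr^{-3/2}\leq j'\leq N$. We use the following fact \cite[Theorem II.13]{DS01}. For a real $p\times q$-matrix with independent standard Gaussian entries, the largest singular value is at most $\sqrt p+\sqrt q+2$ with probability at least $1-e^{-2}$. If $p\leq q$, then the $p$-th singular value is at least $\sqrt q-\sqrt p-2$ with probability at least $1-e^{-2}$.

Let $\Xi\colon\R^{50j'}\to\R^{2N}=\C^N$ be such a Gaussian matrix and let $\pi_x$ be the orthogonal projection onto $T_x$. Then $\pi_x\Xi$ is a Gaussian $2j'\times50j'$-matrix. For fixed $x$, with probability greater than $1/2$, the singular values of $\Xi$ are at most $11\sqrt N$ and the $2j'$ singular values of $\pi_x\Xi$ are at least $3\sqrt{j'}$. We fix $\Xi$ such that this holds for all $x$ in a set $Z''$ containing at least half of $Z'$. Let $H$ be the complex span of the image of $\Xi$.

For $x\in Z''$, we get an $\R$-linear map $y\mapsto b\in H$ with $\pi_xb=\pi_xy$ and
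$$\|b\|\leq4\sqrt{N/j'}\,\|y\|\leq4r^{3/4}\|y\|.$$
Then $y-b\in T_x^\perp$. Hence $y-b=DF(x)\zeta$, where $\zeta$ depends $\R$-linearly on $y$ and $\|\zeta\|\leq\tau^{-1}(1+4r^{3/4})\|y\|\leq\tau^{-2}\|y\|$.

\vspace{2mm}\noindent
Step 2: {\it The reduction at the point $a$.}

\vspace{2mm}\noindent
Let $J\coloneqq DF(a)$. Let $U$ (resp.~$U'$) be spanned by the right (resp.~left) singular vectors of $J$ with singular value smaller than $\alpha$, and let $\pi$ (resp.~$\pi'$) be the orthogonal projection onto it. By regularity of $a$, we have
$$j\coloneqq\dim U=\dim U'\leq4\Lambda N/r.$$
The matrix $J$ maps $U$ into $U'$, and it maps $U^\perp$ isomorphically onto $U'^\perp$. Hence $A\coloneqq(J|_{U^\perp})^{-1}(1-\pi')$ satisfies
\begin{equation} \label{properties of A}
\|A\|\leq\alpha^{-1},\qquad AJ=1-\pi,\qquad\pi'J=\pi'J\pi.
\end{equation}
We put
$$\Phi(\xi)\coloneqq F(a+\xi)-J\xi\qquad\text{and}\qquad\widetilde\Phi\coloneqq\Phi\circ\cut_t.$$
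On the polydisc $|\xi|_\infty\leq t$, the entries of $D\Phi(\xi)=DF(a+\xi)-DF(a)$ have modulus at most $Ct$. By \ref{elementary facts}, the map $\widetilde\Phi$ is Lipschitz on $\C^N$ with constant $Ct\leq\kappa\alpha$. Moreover,
\begin{equation} \label{small support}
\|\xi\|\leq5e^{-r}\ \Longrightarrow\ \Phi(\xi)-\widetilde\Phi(\xi)\text{ has at most $25\Lambda e^{-r}N$ non-zero coordinates.}
\end{equation}

\vspace{2mm}\noindent
Step 3: {\it Construction of algebraic sets $W_E$.}

\vspace{2mm}\noindent
Let $\mathcal E$ be the family of all $E\subset\{1,\dots,N\}$ with $|E|\leq e^{-r/2}N$. The entropy bound for sums of binomial coefficients gives $|\mathcal E|\leq\exp(N/\sqrt r)$. For $E\in\mathcal E$, we view $\C^E$ as a coordinate subspace of $\C^N$. For
$$(u,b,w_0,\dots,w_\ell)\in U\times H\times(\C^E)^{\ell+1},$$
we define $\xi_0\coloneqq0$ and
\begin{equation} \label{algebraic recursion}
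\xi_{i+1}\coloneqq u-A\big(\Phi(\xi_i)+b+w_i\big)\qquad(0\leq i<\ell).
\end{equation}
Then
$$\Psi_E\coloneqq\xi_\ell\in\C^N\qquad\text{and}\qquad G_E\coloneqq\pi'\big(Ju+\Phi(\xi_\ell)+b+w_\ell\big)\in U'$$
are polynomial maps in $(u,b,w_0,\dots,w_\ell)$ of degree at most $\Lambda^\ell$.

By Sard's theorem, there is $y_0\in U'$ with $\|y_0\|\leq\eta/2$ which is a regular value of every $G_E$. Since $\dim U=\dim U'$, the fiber $G_E^{-1}(y_0)$ is empty or has dimension
$$\dim H+(\ell+1)|E|\leq k\coloneqq51\Lambda Nr^{-3/2}.$$
Let $W_E$ be the Zariski closure of $\Psi_E(G_E^{-1}(y_0))$. By Lemma \ref{degree of images}, it is a union of irreducible varieties of dimension at most $k$ whose degrees add up to at most $\Lambda^{\ell(j+k)}$.

\vspace{2mm}\noindent
Step 4: {\it For every $x\in Z''$, some $W_E$ contains a point at distance at most $\frac18e^{-2r}$ from $x-a$.}

\vspace{2mm}\noindent
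Let $y\in U'$ with $\|y\|\leq\eta$. The vectors constructed below depend continuously on $y$. We take $(\zeta,b)$ from \eqref{linear solver}, so that $\|\zeta\|\leq\tau^5$. We put
$$\xi\coloneqq x-a+\zeta,\qquad u\coloneqq\pi\xi,\qquad q\coloneqq F(x+\zeta)-F(x)-DF(x)\zeta.$$
Then $\|\xi\|\leq2e^{-r}$. At most $\tau^2N$ coordinates of $\zeta$ have modulus greater than $\tau^4$. If none of them occurs in the component $F_v$, then Taylor's formula gives $|q_v|\leq C\tau^8\leq\eta/8$. Hence $q$ and $q'\coloneqq\cut_{\eta/8}(q)$ differ in at most $\Lambda\tau^2N$ coordinates. With
$$w\coloneqq q'-q+\Phi(\xi)-\widetilde\Phi(\xi),$$
we obtain from \eqref{linear solver} that
\begin{equation} \label{approximate equation}
y'\coloneqq J\xi+\widetilde\Phi(\xi)+b+w=F(x+\zeta)+b+q'-q=y+F(x)+q'.
\end{equation}
Since $\|F(x)\|\leq e^{-r^2}\leq\eta/8$, we have $\|y'-y\|\leq\eta/4$. Applying $A$ to \eqref{approximate equation} and using \eqref{properties of A}, we get
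\begin{equation} \label{fixed point equation}
\xi=u-A\big(\widetilde\Phi(\xi)+b+w\big)+Ay'.
\end{equation}

Now we define $\xi_0\coloneqq0$ and $\xi_{i+1}\coloneqq u-A(\widetilde\Phi(\xi_i)+b+w)$. The map $A\widetilde\Phi$ is $\kappa$-Lipschitz, so \eqref{fixed point equation} gives $\|\xi_{i+1}-\xi\|\leq\kappa\|\xi_i-\xi\|+2\eta/\alpha$. By induction, $\|\xi_i-\xi\|\leq\kappa^i\|\xi\|+4\eta/\alpha$. It follows that
\begin{equation} \label{iterates}
\|\xi_i\|\leq5e^{-r}\quad(0\leq i\leq\ell)\qquad\text{and}\qquad\|\xi_\ell-\xi\|\leq5\eta/\alpha.
\end{equation}
We put
$$G(y)\coloneqq\pi'\big(Ju+\widetilde\Phi(\xi_\ell)+b+w\big)=\pi'y'+\pi'\big(\widetilde\Phi(\xi_\ell)-\widetilde\Phi(\xi)\big),$$
where the equality uses \eqref{properties of A} and \eqref{approximate equation}. Since $\pi'y=y$, we get
$$\|G(y)-y\|\leq\eta/4+5\kappa\eta\leq\eta/2.$$
Hence $y\mapsto y-G(y)+y_0$ is a continuous self-map of the closed ball of radius $\eta$ in $U'$. By Brouwer's fixed point theorem, we can choose $y$ with $G(y)=y_0$.

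For this $y$, let $w_i\coloneqq w+\widetilde\Phi(\xi_i)-\Phi(\xi_i)$ for $0\leq i\leq\ell$, and let $E$ be the union of the supports of these vectors. By \eqref{small support} and \eqref{iterates}, we have
$$|E|\leq\Lambda\tau^2N+25(\ell+2)\Lambda e^{-r}N\leq e^{-r/2}N,$$
and so $E\in\mathcal E$. By the choice of the $w_i$, the vectors $\xi_i$ satisfy \eqref{algebraic recursion}, and we have $G_E(u,b,w_0,\dots,w_\ell)=G(y)=y_0$. Therefore $\xi_\ell\in W_E$. Finally,
$$\|\xi_\ell-(x-a)\|\leq5\eta/\alpha+\tau^5\leq\tfrac18e^{-2r}.$$

\vspace{2mm}\noindent
Step 5: {\it We have $|Z'|\leq\exp(CN/\sqrt r)$.}

\vspace{2mm}\noindent
Step 4 gives $|Z''|$ points of $\bigcup_{E}W_E$. They have norm at most $2e^{-r}$, and they are $\frac14e^{-2r}$-separated. By Step 3 and Lemma \ref{packing}, we get
$$|Z'|\leq2^{j'}\cdot|\mathcal E|\cdot\Lambda^{\ell(j+k)}\cdot(1+16e^r)^{2k}.$$
We have $\ell\leq C\sqrt r$, $j\leq CN/r$ and $j',k\leq CNr^{-3/2}$. So the logarithm of each of the four factors is at most $CN/\sqrt r$.
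\end{proof}

\subsection{The cluster bound}

The losses in Proposition \ref{one step} are summable when $r$ is doubled repeatedly. This gives a bound which does not depend on the finer scale.

\begin{theorem} \label{two scales}
Let $r\geq r_0$ and $k\in\N$. If $Z$ is a set of $4^kr^2$-regular points of diameter at most $e^{-r}$, then
$$\cov(Z,e^{-2^kr})\leq\exp(CN/\sqrt r).$$
\end{theorem}

\begin{proof}
We apply Proposition \ref{one step} with $r,2r,\dots,2^{k-1}r$, each time to the pieces of $Z$ obtained before. The claim follows from $\sum_{i\geq0}2^{-i/2}<4$.
\end{proof}

\begin{corollary} \label{cluster bound}
Let $r\geq r_0$. Let $Z$ be a set of zeros of $F$ of diameter at most $e^{-r}$ such that $|x|_\infty\leq\Lambda$ and $|\det DF(x)|\geq e^{-\Lambda N}$ for all $x\in Z$. Then
$$|Z|\leq\exp(CN/\sqrt r).$$
\end{corollary}

\begin{proof}
Let $C_0\geq1$ be the bound for $\|DF(x)\|$ from \ref{elementary facts}. For $x\in Z$ and $\rho>0$, we have
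$$-\Lambda\leq\tfrac1N\log|\det DF(x)|\leq-\rho\,\nu\big(DF(x),e^{-\rho}\big)+\log C_0.$$
After replacing $\Lambda$ by $\Lambda+\lceil\log C_0\rceil$, the points of $Z$ are therefore $T$-regular for every $T$. They are simple zeros of $F$, so $Z$ is finite. It remains to apply Theorem \ref{two scales} with $k$ so large that $Z$ is $e^{-2^kr}$-separated.
\end{proof}

%----------------------------------------------------------------------
\section{Evolution systems} \label{section: evolution}

Throughout this section, $P$ is an evolution system with data $\theta$, $s_0$ and $L$ as in \S\ref{subsec: notation}.

\subsection{Small singular values}

The following estimate is a version for sofic groups of the log-H\"older continuity of the density of states, due to Craig and Simon \cite{CS83}. The proof uses Herman's subharmonicity argument \cite{Her83}.

\begin{lemma} \label{small singular values}
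For every $R>0$, there is $\Lambda$ with the following property. For every $T>0$ and all sufficiently large $n$, we have
$$\nu\big(DF_n(x),e^{-r}\big)\leq\Lambda/r\qquad\text{whenever }|x|_\infty\leq R\text{ and }0<r\leq T.$$
\end{lemma}

\begin{proof}
We write $DF_n(x)=\sum_{s\in S}J_s$ with $(J_s\xi)_v=A_{v,s}\xi_{vs}$. Here $A_{v,s}$ is the $m\times m$-matrix $\partial P/\partial x_s$ evaluated at $(x_{vs'})_{s'\in S}$. We have $A_{v,s_0}=L$ and $\sum_s\|J_s\|\leq C_0$, where $C_0$ depends only on $P$ and $R$. For $\operatorname{Re}z\geq0$, we put
$$J(z)\coloneqq\sum_{s\in S}e^{z(\theta(s)-\theta(s_0))}J_s,\qquad\phi(z)\coloneqq\frac1{N_n}\log\det\big(J(z)^*J(z)+e^{-2T}\big).$$
By the Cauchy--Binet formula, the determinant is a sum of squared moduli of holomorphic functions. Hence $\phi$ is subharmonic. It is bounded and continuous on the closed half-plane. For real $z\to\infty$, we have $J(z)\to J_{s_0}$. The maximum principle for bounded subharmonic functions gives
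\begin{equation} \label{sup on the axis}
\sup_{\operatorname{Re}z=0}\phi(z)\geq\lim_{z\to+\infty}\phi(z)\geq\frac2m\log|\det L|.
\end{equation}

Let $\operatorname{Re}z=0$. For fixed $k$, we have
$$\tr\big((J(z)^*J(z))^k\big)=\sum e^{z\theta(g)}\tr\big(J_{s_1}^*J_{s_1'}\cdots J_{s_k}^*J_{s_k'}\big),$$
where the sum is over $s_1,s_1',\dots,s_k,s_k'\in S$ and where $g\coloneqq s_1^{-1}s_1'\cdots s_k^{-1}s_k'$. Each product on the right is a block diagonal matrix of bounded norm, composed with a permutation of $V_n$ which agrees with $v\mapsto vg$ outside $o(|V_n|)$ points. If $\theta(g)\neq0$, then $g\neq1$, and so the trace of the product is $o(N_n)$. Hence the left hand side is independent of $z$ up to $o(N_n)$, uniformly in $x$ and $z$.

We approximate the function $\log(\,\cdot+e^{-2T})$ uniformly on $[0,C_0^2]$ by polynomials. This shows that $\phi(z)=\phi(0)+o(1)$ on the imaginary axis, again uniformly in $x$ and $z$. By \eqref{sup on the axis}, we get $\phi(0)\geq\frac2m\log|\det L|-1$ for large $n$. On the other hand, for $0<r\leq T$ we have
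$$\phi(0)\leq\nu\big(DF_n(x),e^{-r}\big)\log(2e^{-2r})+\log(C_0^2+1).$$
Comparing the two bounds proves the lemma with $\Lambda$ independent of $T$.
\end{proof}

\subsection{Semicontinuity and the entropy formula}

\begin{theorem} \label{semicontinuity}
For every $R>0$, there are constants $C$ and $r_0$ such that
$$h_\Sigma(\mu)\leq h_\Sigma(\mu,e^{-r})+C/\sqrt r$$
for all $r\geq r_0$ and all invariant probability measures $\mu$ on $X_P(R)$. In particular, $h_\Sigma(\mu)$ is upper semicontinuous in $\mu$.
\end{theorem}

\begin{proof}
We choose an integer $\Lambda\geq R$ as in Lemma \ref{small singular values} such that all $F_n$ are $\Lambda$-sparse. Let $k\in\N$ and $T\coloneqq4^kr^2$. If $\mathcal O$ is a small neighborhood of $\mu$, then $M_n(\mathcal O)\subset M_n(e^{-T})$ by \ref{measure entropy}. For large $n$, this set consists of $T$-regular points of $F_n$. Theorem \ref{two scales} gives
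$$\cov\big(M_n(\mathcal O),e^{-2^kr}\big)\leq\cov\big(M_n(\mathcal O),e^{-r}\big)\exp(CN_n/\sqrt r).$$
Hence $h_\Sigma(\mu,e^{-2^kr})\leq h_\Sigma(\mu,e^{-r})+Cm/\sqrt r$. Letting $k\to\infty$ proves the inequality. It shows that $h_\Sigma$ is a uniform limit of the upper semicontinuous functions $h_\Sigma(\,\cdot\,,e^{-r})$.
\end{proof}

\begin{theorem} \label{entropy formula}
If $P$ is an evolution system and $(P,\Sigma)$ is proper, then $h_\Sigma(X_P)=\log\Bez$.
\end{theorem}

\begin{proof}
By Theorem \ref{upper bound}, only the lower bound is needed. Let $R\geq1$ be given by Lemma \ref{properness} for $B=1$. We choose an integer $\Lambda\geq R$ as in \ref{finite models} and in Lemma \ref{small singular values}. Let $C$ and $r_0$ be the constants of Theorem \ref{two scales} for this $\Lambda$. We fix $r\geq r_0$ and $0<\eta\leq1$, and we write $N=N_n$.

\vspace{2mm}\noindent
Step 1: {\it There is $y_n$ with $|y_n|_\infty\leq\eta$ such that $|\det DF_n(x)|\geq(\eta/2R)^N$ for all $x$ in $Z_n\coloneqq F_n^{-1}(y_n)$.}

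\vspace{2mm}\noindent
Consider the set of $x\in K^{V_n}$ with $|\det DF_n(x)|<(\eta/2R)^N$. By the area formula, its image under $F_n$ has Lebesgue measure at most
$$(\eta/2R)^{2N}(\pi R^2)^N=4^{-N}(\pi\eta^2)^N.$$
So the image misses a point $y_n$ of the polydisc of radius $\eta$. Since $F_n^{-1}(y_n)\subset K^{V_n}$, this point has the required property. In particular, all zeros of $F_n-y_n$ are simple. By Lemma \ref{properness}, we get $|Z_n|=\Bez^{|V_n|}$. Note also that $Z_n\subset M_n(\eta)$.

\vspace{2mm}\noindent
Step 2: {\it We have $\liminf_n|V_n|^{-1}\log\cov(Z_n,e^{-r})\geq\log\Bez-Cm/\sqrt r$.}

\vspace{2mm}\noindent
We apply Corollary \ref{cluster bound} to $F_n-y_n$, with $\Lambda$ replaced by $\Lambda+\lceil\log(2R/\eta)\rceil$. This gives a constant $C_\eta$ such that, for all large $k$ and all $n$, a subset of $Z_n$ of diameter at most $e^{-2^kr}$ has at most $\exp(C_\eta N/\sqrt{2^kr})$ elements. We fix such a $k$. By Lemma \ref{small singular values}, for large $n$ the points of $Z_n$ are $4^kr^2$-regular for $F_n-y_n$ with respect to the original $\Lambda$. Theorem \ref{two scales} yields
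$$\Bez^{|V_n|}=|Z_n|\leq\cov(Z_n,e^{-r})\cdot\exp\big(CN/\sqrt r\big)\cdot\exp\big(C_\eta N/\sqrt{2^kr}\big).$$
Step 2 follows by letting $n\to\infty$ and then $k\to\infty$.

\vspace{2mm}
The bound in Step 2 does not depend on $\eta$. By \eqref{entropy definition}, we get $h_\Sigma(X_P)\geq\log\Bez-Cm/\sqrt r$. Letting $r\to\infty$ proves the theorem.
\end{proof}

\begin{corollary} \label{ma measure}
Under the hypotheses of Theorem \ref{entropy formula}, there is an invariant probability measure $\mu$ on $X_P$ with $h_\Sigma(\mu)=\log\Bez$.
\end{corollary}

\begin{proof}
By the variational principle, $\log\Bez$ is the supremum of $h_\Sigma$ over the compact set of invariant probability measures. By Theorem \ref{semicontinuity}, the supremum is attained.
\end{proof}

This completes the proofs of Theorems \ref{theorem A} and \ref{theorem B}. We return to the equations from the introduction.

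\begin{example} \label{running example: evolution}
Equation \eqref{lattice henon} is monic after division by the leading coefficient of $p$. Let $S$ consist of $0$ and of the $s$ with $a_s\neq0$, and let $\theta$ be a linear form which is injective on $S$. After changing the sign of $\theta$ if necessary, its maximum on $S$ is attained at some $s_0\neq0$. Hence \eqref{lattice henon} is an evolution system, and its entropy is $\log d$.

Now consider the running example \eqref{allen-cahn} on $\Z^k$ or on a free group, with the standard generators. For $a\neq0$, it is an evolution system: we let $\theta$ send the first generator to $1$ and the other ones to $0$. The case $a=0$ is the full shift. So the entropy is $\log3$ for every $a\in\C$ and every sofic approximation.
\end{example}

\begin{example} \label{example: coupled map lattices}
A \emph{coupled map lattice} is an evolution system over $\Gamma=\Z\times\Z^k$ of the form
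$$x_{t+1,v}=\sum_ua_u\,p(x_{t,v+u}),$$
where the sum is finite and $p$ has degree $d\geq2$. Suppose that $\sum_ua_uz^u$ does not vanish on the unit torus. By Wiener's lemma, convolution with $(a_u)$ is then invertible on $\ell^\infty(\Z^k)$. So the system has no zeros at infinity, and the bounded complex solutions have entropy $\log d$.

Now let $p(x)=\lambda x(1-x)$ with $0<\lambda\leq4$, and let $(a_u)$ be any finitely supported probability vector. The solutions with values in $[0,1]$ form a non-empty compact invariant set. By Theorem \ref{semicontinuity}, the space-time shift on this set has a measure of maximal entropy.
\end{example}

\begin{remark}
For H\'enon maps, the measure of maximal entropy is unique by a theorem of Bedford, Lyubich and Smillie \cite{BLS93}. We do not know whether this holds for \eqref{lattice henon} when $k\geq2$.
\end{remark}

%----------------------------------------------------------------------
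\section{Monic systems over arbitrary sofic groups} \label{section: monic}

Here $P$ is monic, so $(P,\Sigma)$ is proper for every $\Sigma$. Lemma \ref{small singular values} is not available. We replace it by lower bounds for products of Jacobians.

\begin{proposition} \label{jacobian criterion}
Let $\mathcal I\subset\N$ be infinite. For $n\in\mathcal I$, let $Z_n$ be a set of zeros of $F_n$. If there is $A\geq0$ with
$$\prod_{x\in Z_n}|\det DF_n(x)|\geq e^{-AN_n|Z_n|}\qquad(n\in\mathcal I),$$
then $h_\Sigma(X_P)\geq\limsup_{n\in\mathcal I}|V_n|^{-1}\log|Z_n|$.
\end{proposition}

\begin{proof}
Let $R$ be given by Lemma \ref{properness} for $B=0$. By \ref{elementary facts}, there is $C_1>0$ such that $C_1N_n-\log|\det DF_n(x)|$ is non-negative on $Z_n$. Its average over $Z_n$ is at most $(A+C_1)N_n$. By Markov's inequality, at least half of the points of $Z_n$ satisfy $|\det DF_n(x)|\geq e^{-(2A+C_1)N_n}$. We apply Corollary \ref{cluster bound} to these points, with $\Lambda$ large enough. For $r\geq r_0$, we get
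$$\cov(Z_n,e^{-r})\geq\tfrac12|Z_n|\exp(-CN_n/\sqrt r).$$
Since $Z_n\subset M_n(\eta)$ for every $\eta>0$, the claim follows from \eqref{entropy definition} by letting $r\to\infty$.
\end{proof}

\begin{theorem} \label{generic constant term}
For all $c\in\C^m$ outside a pluripolar set, we have $h_\Sigma(X_{P-c})=\log\Bez$.
\end{theorem}

\begin{proof}
We view $c$ as a constant vector in $(\C^m)^{V_n}$ and put
$$\Delta_n(c)\coloneqq\prod_{F_n(x)=c}\det DF_n(x),\qquad u_n\coloneqq\frac{\log|\Delta_n|}{N_n\Bez^{|V_n|}},$$
where the solutions are counted with multiplicity. As $F_n$ is finite, $\Delta_n$ is holomorphic. By Lemma \ref{properness}, the functions $u_n$ are locally uniformly bounded from above.

We claim that $u_n(c_0)\geq-\log2$ for all $n$, where $c_0\coloneqq(t^{d_1},\dots,t^{d_m})$ and $t\geq1$ is large. We substitute $x=tz$ and divide the equations of degree $d_k$ by $t^{d_k}$. Then $F_n(x)=c_0$ becomes
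$$z_{v,k}^{d_k}+t^{-1}q_{v,k}(z)=1.$$
Here $\deg q_{v,k}<d_k$, and the map $q$ is $\Lambda$-sparse with $\Lambda$ independent of $n$ and $t$. The equation for a coordinate of largest modulus shows that $|z|_\infty\leq2$ for every solution. Hence $z_{v,k}^{d_k}=1+O(1/t)$ for all $v$ and $k$. So the Jacobian of the new system is the sum of a diagonal matrix with entries of modulus at least $3/4$ and of a matrix of norm $O(1/t)$. Its singular values are at least $1/2$ for large $t$. We obtain $DF_n(x)$ from it by multiplying the rows with $t^{d_k-1}\geq1$. This proves the claim.

The upper regularizations $(\sup_{n\geq k}u_n)^*$ decrease to a plurisubharmonic function $u$ with $u(c_0)\geq-\log2$. By the theorem of Bedford and Taylor \cite[Theorem 7.1]{BT82}, each supremum agrees with its regularization outside a pluripolar set. The set $\{u=-\infty\}$ is pluripolar as well. Hence $\limsup_nu_n(c)>-\infty$ for all $c$ outside a pluripolar set.

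For such $c$, there is $A\geq0$ with $u_n(c)\geq-A$ for infinitely many $n$. For these $n$, the $\Bez^{|V_n|}$ zeros of $F_n-c$ are simple. Proposition \ref{jacobian criterion} for $P-c$ and Theorem \ref{upper bound} finish the proof.
\end{proof}

For algebraic coefficients, the bound for the Jacobians comes from arithmetic. For linear equations, this use of integrality goes back to L\"uck \cite{Luc94}.

\begin{theorem} \label{algebraic coefficients}
Let the coefficients of $P$ lie in a number field $k\subset\C$, and let $Z_n$ be the set of simple zeros of $F_n$. Then $h_\Sigma(X_P)\geq\limsup_n|V_n|^{-1}\log|Z_n|$.
\end{theorem}

\begin{proof}
The points of $Z_n$ are algebraic, and they are permuted by $\mathrm{Gal}(\overline k/k)$. Hence
$$\Delta_n\coloneqq\prod_{x\in Z_n}\det DF_n(x)$$
lies in $k^\times$. Let $w$ be a place of $k$, and extend $|\ |_w$ to $\overline k$. For a zero $x$ of $F_n$, we consider the monic equation belonging to a coordinate of largest absolute value. It shows that all coordinates of $x$ have absolute value at most $R_w$, with $R_w$ independent of $n$. We can take $R_w=1$ if $w$ is non-archimedean and the coefficients of $P$ are integral at $w$.

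By sparsity, we get $|\det DF_n(x)|_w\leq C_w^{N_n}$, where $C_w\geq1$ is independent of $n$ and equals $1$ for all but finitely many $w$. So $|\Delta_n|_w\leq C_w^{N_n|Z_n|}$ for every $w$. By the product formula, the usual absolute value on $k\subset\C$ satisfies $|\Delta_n|\geq e^{-AN_n|Z_n|}$ with $A$ independent of $n$. Now Proposition \ref{jacobian criterion} applies.
\end{proof}

Together with Lemma \ref{properness} and Theorem \ref{upper bound}, this proves Theorem \ref{theorem C}. Simplicity of the zeros is an algebraic property, so it can be checked at any place of $k$.

\begin{example} \label{running example: arithmetic}
Consider \eqref{allen-cahn} on any finitely generated sofic group. Suppose that $a$ is algebraic and that $|a|_w<1$ for a non-archimedean place $w$ of odd residue characteristic. For example, $a$ can be any rational number whose numerator has an odd prime factor. The zeros of $F_n$ are integral at $w$, and their coordinates reduce to $0$ or $\pm1$. The Jacobian reduces to a diagonal matrix with entries $-1$ and $2$, and so it is invertible. Hence all zeros are simple, and the bounded complex solutions have entropy $\log3$, however large $|a|$ is.
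\end{example}

%----------------------------------------------------------------------
\appendix

\section{Degrees and separated sets}

We prove the two standard estimates for affine varieties which were used in Proposition \ref{one step}. Neither depends on the dimension of the ambient space. We use the B\'ezout inequality in the following form \cite{Hei83}: if $Y$ is irreducible and $Y'\subset Y$ is cut out by $j$ polynomials of degree at most $\delta$, where $\delta\geq1$, then the degrees of the irreducible components of $Y'$ add up to at most $\delta^j\deg Y$.

\begin{lemma} \label{degree of images}
Let $Y\subset\C^p$ be an algebraic set of dimension at most $k$, defined by $j$ polynomials of degree at most $\delta$. Let $\Psi\colon\C^p\to\C^N$ be a polynomial map of degree at most $\delta$. Then the Zariski closure of $\Psi(Y)$ is a union of irreducible varieties of dimension at most $k$ whose degrees add up to at most $\delta^{j+k}$.
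\end{lemma}

\begin{proof}
The degrees of the components of $Y$ add up to at most $\delta^j$. Let $Y_0$ be a component, let $W$ be the closure of $\Psi(Y_0)$ and let $k'\coloneqq\dim W\leq k$. A general affine subspace of codimension $k'$ meets $W$ in $\deg W$ points, all of which lie in $\Psi(Y_0)$. Its preimage in $Y_0$ has at least $\deg W$ components, and it is cut out by $k'$ polynomials of degree at most $\delta$. Hence $\deg W\leq\delta^k\deg Y_0$.
\end{proof}

The second estimate is the volume argument used by Gromov in \cite{Gro03}.

\begin{lemma} \label{packing}
Let $W\subset\C^N$ be an irreducible variety of dimension $k$. Then a $2\varepsilon$-separated subset of $W$ which lies in a closed ball of radius $\rho$ has at most $(1+\rho/\varepsilon)^{2k}\deg W$ elements.
\end{lemma}

\begin{proof}
Let $c_k$ be the volume of the unit ball of $\C^k$. By Lelong's monotonicity theorem, the ratio $\operatorname{vol}_{2k}(W\cap B(z,t))/(c_kt^{2k})$ increases with $t$. It tends to $\deg W$ for $t\to\infty$, and it is at least $1$ if $z\in W$, see \cite[Chapter 3]{Chi89}. The balls of radius $\varepsilon$ around the given points are disjoint and lie in a ball of radius $\rho+\varepsilon$. Comparing the volumes of their intersections with $W$ gives the claim.
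\end{proof}

\end{document}
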